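\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remarks}[Theorem]{Remarks}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\chara}{char}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
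\let\epsilon\varepsilon
\let\phi\varphi

\begin{document}

\title{Betti diagrams of irreducible varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to multiples, the Betti diagrams of line bundles on smooth
curves, of ideals in graded domains and, in characteristic zero and after
deleting one generator, of graded prime ideals. In each case the condition is
that consecutive degree sequences of the Boij--S\"oderberg decomposition
interlace.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be an algebraically closed field and $S=K[x_1,\ldots,x_n]$ the standard
graded polynomial ring, with graded maximal ideal $\mm$. A {\em diagram} is an
array $D=(D_{ij})$ of rational numbers, $i\geq 0$, $j\in\ZZ$, with finite
support $\supp D$. We write $\epsilon_{ij}$ for the diagram whose only nonzero
entry is a $1$ in position $(i,j)$, and $\beta(M)$ for the Betti diagram of a
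finitely generated graded $S$-module $M$. A {\em degree sequence of length $p$}
is a sequence of integers $d=(d_0<\cdots<d_p)$. We put $d_i=\infty$ for $i>p$
and compare degree sequences termwise. The {\em pure diagram} of $d$ is
\[
\pi(d)=\sum_{i=0}^p\ \prod_{l\neq i}\frac{1}{|d_l-d_i|}\ \epsilon_{i,d_i}.
\]

The multiplicity conjecture of Herzog, Huneke and Srinivasan \cite{HS} bounds
the multiplicity of $S/I$ by products of the extreme shifts in its resolution.
Herzog and Zheng \cite{HZ} verified it in several cases, along with the
refinement that the bounds are attained only by pure resolutions. Behind this
conjecture lies the problem of describing all Betti diagrams. For modules, and
up to multiples, the solution was conjectured by Boij and S\"oderberg
\cite{BS1} and proved in \cite{ES} and \cite{BS2}. For $M\neq 0$ the diagram
$D=\beta(M)$ has a unique expression
\begin{equation}\label{chain}
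D=\sum_{k=1}^s a_k\pi(d^k),\qquad a_k\in\mathbb{Q}_{>0},\quad d^1<\cdots<d^s.
\end{equation}
Conversely, if $d$ has length $p\leq n$, then a multiple of $\pi(d)$ is the
Betti diagram of a Cohen--Macaulay module of codimension $p$. In (\ref{chain})
the length of $d^1$ is the projective dimension of $M$, the length $c$ of $d^s$
is its codimension, and its multiplicity is the sum of the numbers $a_k/c!$
over the $d^k$ of length $c$. We use the same terms for any diagram of the form
(\ref{chain}), and denote its multiplicity by $e(D)$.

This theorem realizes (\ref{chain}) by a direct sum, which has little in common
with the modules attached to a projective variety. So it leaves two questions
open.

\medskip\noindent
{\bf Question 1.} {\em Up to multiples, what are the Betti diagrams of torsion
free modules of rank one over graded domains $S/P$? In particular, what are the
possible dimensions of Green's Koszul cohomology groups \cite{G} of a line
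bundle on a smooth curve?}

\medskip
A proper multiple of the Betti diagram of an ideal $I\neq0$ never belongs to an
ideal, since it has the wrong rank. This is remedied by passing to the {\em
reduced diagram} $\bar\beta(I)=\beta(I)-\epsilon_{0,a}$, where $a$ is the least
degree of a generator of $I$. For a prime ideal which is not principal nothing
is lost, because $a=e(\bar\beta(I))$.

\medskip\noindent
{\bf Question 2.} {\em Up to multiples and shifts, what are the reduced
diagrams of graded prime ideals? In particular, what are those of smooth
connected space curves?}

\medskip
Answers are known in special cases. Pure diagrams are realized by modules of
rank one on hyperdeterminantal varieties, by work of Berkesch, Erman, Kummini
and Sam \cite{BEKS}. Line bundles on plane curves correspond to determinantal
representations, see Beauville \cite{Be}. The numerical invariants of smooth
arithmetically Cohen--Macaulay space curves were determined by Gruson and
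Peskine \cite{GP}, Sauer \cite{Sa}, and Geramita and Migliore \cite{GM}, and
those of arithmetically Buchsbaum curves by Chang \cite{C2}. Beyond this, the
theory in codimension two proceeds one liaison class at a time, see \cite{MP}
and \cite{N}. In the opposite direction, Eisenbud, Erman and Schreyer
\cite{EES} showed that a module of finite length has a submodule with diagram
$a_1\pi(d^1)$ if $d^1$ is sufficiently far from $d^2$.

We answer both questions by a single condition. Say that two degree sequences
$d\leq d'$ {\em interlace} if
\[
d_i\leq d'_i<d_{i+1}\quad\text{whenever } d_{i+1}<\infty .
\]
Their lengths then differ by at most one. We call the diagram (\ref{chain})
{\em interlacing} if $d^k$ and $d^{k+1}$ interlace for all $k$.

In Section 1 we prove that the Betti diagram of a torsion free module of rank
one over a graded domain is interlacing. We use a version of the pairing of
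Eisenbud and Erman \cite{EE} in which the test sheaf moves in a universal
family.

Section 2 contains the converse. In every codimension $c\geq 1$ and every
projective dimension, each interlacing diagram has a multiple that belongs to
such a module. In the Cohen--Macaulay case the module may be taken to come from
a line bundle on a smooth linearly normal curve in $\PP^{c+1}$. As a
consequence, the bounds of the multiplicity conjecture for modules cannot be
improved for these line bundles, whatever the extreme shifts are.

In Section 3 we show that, in characteristic zero and for $n\geq 4$, the
reduced diagrams of prime ideals are, up to multiples and shifts, exactly the
interlacing diagrams of codimension one and projective dimension at most $n-2$.
Here every sufficiently large integral multiple occurs, and for $n=4$ it is
realized by a smooth connected curve.

\section{The interlacing condition}

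By a {\em rank one module} over a graded domain $S/P$ we mean a finitely
generated graded torsion free $S/P$-module of rank one. Up to shifts these are
the nonzero graded ideals of $S/P$. Betti diagrams are always taken over $S$.

\begin{Theorem}\label{necessary}
Let $P\subset S$ be a graded prime ideal of height $c\geq 1$ and $M$ a rank one
module over $S/P$. Then $\beta(M)$ is interlacing.
\end{Theorem}

We begin with two facts that will be used again later. Let $d$ have length $p$,
and let $g$ be a polynomial of degree at most $p$ in which $t^p$ has the
coefficient $g_p$. Lagrange interpolation gives
\begin{equation}\label{lagrange}
\sum_{i,j}(-1)^i\pi(d)_{ij}\,g(j)=(-1)^pg_p.
\end{equation}

Next let $Z=(\PP^1)^\mu$ and $\cL=\OO_Z(1,\ldots,1)$. For $z\in\ZZ^\mu$ put
\[
\cN_z=\OO_Z(z_1-1,\ldots,z_\mu-1),\qquad q_z(j)=|\{l : z_l<j\}|.
\]
By the K\"unneth formula, the cohomology of $\cN_z\otimes\cL^{-j}$ is
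concentrated in degree $q_z(j)$ and has dimension $\prod_l|z_l-j|$. The
following is a variant of the computation of Betti numbers in \cite[Section
2]{EE}.

\begin{Lemma}\label{push}
Let $R$ be a standard graded polynomial ring and $\cG$ a bounded complex of
graded sheaves on $\Spec R\times Z$ whose differentials vanish on $\{0\}\times
Z$. Suppose that each $\cG_i$ is a finite direct sum of sheaves
$R(-j)\boxtimes(\cN_z\otimes\cL^{-j})$. Then $\mathbf{R}\Gamma(\cG)$ is
represented by a minimal complex of graded free $R$-modules, to which each such
summand of $\cG_i$ contributes $\prod_l|z_l-j|$ copies of $R(-j)$ in
homological degree $i-q_z(j)$.
\end{Lemma}

\begin{proof}
Let $C$ be the total \v{C}ech complex of $\cG$ for a finite affine cover of
$Z$. It is a bounded complex of graded free $R$-modules with finitely generated
homology. Hence it is quasi-isomorphic to a minimal complex $H$ of finitely
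generated graded free modules, and $H\otimes_RK$ is the homology of
$C\otimes_RK$. By hypothesis, $C\otimes_RK$ is the direct sum of the suitably
shifted \v{C}ech complexes of the sheaves $\cN_z\otimes\cL^{-j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}]
Write $\beta(M)$ as in (\ref{chain}), and suppose that $d=d^k$ and $d^{k+1}$ do
not interlace. Let $p\geq c$ be the length of $d$. Then there is an index $h<p$
with
\[
\theta:=d_{h+1}\leq d^{k+1}_h.
\]
Write $\beta(M)=D'+D''$, where $D'=\sum_{l\leq k}a_l\pi(d^l)$. Let
$Z=(\PP^1)^{p-1}$, and let $z$ be obtained from $d$ by omitting $d_h$ and
$d_{h+1}$. We derive a contradiction in four steps.

\medskip
(i) Let $T=\Spec R$ be the affine space of linear maps $\tau\colon S_1\to
H^0(Z,\cL)$. For $y\in Z$, a trivialization of $\cL$ at $y$ gives a point
$\tau(y)\in\Spec S$. Locally on $Z$, the map $(\tau,y)\mapsto\tau(y)$ is the
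projection of a product onto one of its factors, since $\cL$ is globally
generated. Let $X=\Spec S/P$. It follows that
\[
Y=\{(\tau,y)\in T\times Z : \tau(y)\in X\}
\]
is integral of codimension $c$, and that the minimal free resolution of $M$
pulls back to a resolution of a torsion free sheaf $\cM$ of rank one on $Y$.
Here $S(-j)$ pulls back to $R(-j)\boxtimes\cL^{-j}$.

Twist this resolution by $\cN_z$, and let $(H,\partial)$ be the minimal complex
given by Lemma \ref{push}. Its homology in degree $\nu$ is
$H^{-\nu}(Y,\cM\otimes\cN_z)$. So $H$ is exact in positive degrees. If
$\qq\subset R$ is the prime ideal of the image of $Y$, then all homology is
annihilated by $\qq$, and the homology $U$ in degree $0$ is torsion free over
$R/\qq$.

\medskip
(ii) An entry of $\beta(M)$ in position $(i,j)$ contributes nothing to $H$ if
$j$ is one of the $z_l$. Otherwise it contributes generators of degree $j$ to
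$H_\nu$, where $\nu=i-q_z(j)$. The entries of $D'$ satisfy $j\leq d_i$. Those
of $D''$ satisfy $i\leq p$ and $j\geq d_i^{k+1}\geq d_i$. For the contributing
entries this gives
\[
\begin{array}{c|cccc}
 & i<h & i=h & i=h+1 & i>h+1\\ \hline
D' & \nu\geq0,\ j<\theta & \nu\geq0,\ j<\theta & \nu\geq1,\ j\leq\theta &
\nu\geq2\\
D'' & \nu\leq-1 & \nu\leq0,\ j\geq\theta & \nu\leq1,\ j>\theta &
\nu\leq1,\ j>\theta.
\end{array}
\]
Let $H'_0\subset H_0$ be spanned by the generators of degree $<\theta$, and
$H'_1\subset H_1$ by those of degree $\leq\theta$. Put $H'_\nu=H_\nu$ for
$\nu\geq2$ and $H'_\nu=0$ for $\nu<0$. The table shows that the generators of
$H'$ are counted precisely by the contribution of $D'$.

Now apply (\ref{lagrange}) to $g(t)=\prod_l(z_l-t)$, which has degree $p-1$,
and to $-tg(t)$. All degree sequences in $D'$ have length at least $p$. Writing
$\delta(G)=-\sum_{\nu,j}(-1)^\nu j\,\beta_{\nu j}(G)$, we obtain
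\begin{equation}\label{euler}
\sum_\nu(-1)^\nu\rank H'_\nu=0,\qquad
\delta(H')=\sum_{l\leq k,\ d^l\text{ of length }p}a_l>0.
\end{equation}

\medskip
(iii) We claim that $H'$ is a subcomplex which resolves a torsion submodule of
$U$. By exactness and (\ref{euler}),
\[
\rank\Ker\partial_1=\sum_{\nu\geq2}(-1)^\nu\rank H_\nu=\rank H'_1-\rank H'_0 .
\]
Since $H$ is minimal, $\partial_1(H'_1)\subset H'_0$. Therefore
$H'_1\cap\Ker\partial_1$ has at least this rank, and so exactly this rank. This
has two consequences. First, $Q=H'_0/\partial_1(H'_1)$ is a torsion module, so
that $\partial_0$ vanishes on $H'_0$. Second, $\Ker\partial_1\subset H'_1$,
because $H'_1$ is a direct summand of $H_1$. Thus $H'$ is a subcomplex and a
resolution of $Q$.

If $v\in H_1$ and $\partial_1v\in H'_0$, then $f\partial_1v=\partial_1v'$ for
some $0\neq f\in R$ and $v'\in H'_1$. Hence $fv-v'\in H'_1$, and so $v\in
H'_1$. This shows that $Q\to U$ is injective, and the claim follows.

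If a bounded complex $G$ of graded free modules has torsion homology, its
Hilbert series shows that $\delta(G)$ is the alternating sum of the degrees of
the codimension one cycles of its homology modules. So (\ref{euler}) implies
that $Q$ has codimension one. As $Q\subset U$, the prime $\qq$ has height one.

\medskip
(iv) Suppose $p>c$, and let $\tau\in T$. If the sections $\tau(x_i)$ have a
common zero $y$, then $(\tau,y)\in Y$. Otherwise they define a finite morphism
$Z\to\PP^{n-1}$. Its image has dimension $p-1\geq c$ and therefore meets $\Proj
S/P$. So $Y\to T$ is surjective and $\qq=0$, a contradiction.

Hence $p=c$. The set of $\tau$ for which some $\tau(y)$ is a singular point of
$X$ has codimension at least $(c+1)-(c-1)=2$. Discard this set, and let
$\xi\subset Z$ be a subscheme of length two. Since $\cL$ is very ample, the
condition that $\xi$ lies in the fibre $Y_\tau$ has codimension $2c$: it
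defines the preimage, under a surjective linear map, of $X\times X$ or of the
tangent bundle of the smooth locus of $X$. The subschemes $\xi$ depend on
$2(c-1)$ parameters. So outside a subset of codimension two in $T$, the fibres
$Y_\tau$ have length at most one.

It follows that $Y\to T$ is a closed immersion near the point $\qq$. Thus the
only homology of $H_\qq$ is $U_\qq$, and this has length one. Consequently
$Q_\qq=U_\qq$ and $\delta(H)=\delta(H')$. But all $d^l$ with $l>k$ have length
$c=p$, so (\ref{lagrange}) gives $\delta(H)-\delta(H')=\sum_{l>k}a_l>0$. This
is the desired contradiction.
\end{proof}

\section{Rank one modules and line bundles on curves}

We now show that, up to multiples, Theorem \ref{necessary} gives the only
restriction. For a sheaf $\cF$ on $\PP^{n-1}$ we write
$\Gamma_*(\cF)=\bigoplus_tH^0(\cF(t))$.

\begin{Theorem}\label{sufficient}
Let $D$ be a diagram of the form {\em(\ref{chain})}, of codimension $c\geq1$
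and projective dimension $p$, and let $n\geq\max\{c+2,p+1\}$. The following
conditions are equivalent:
\begin{enumerate}
\item[(a)] $D$ is interlacing;
\item[(b)] a positive multiple of $D$ is the Betti diagram of a rank one module
over $S/P$, for some graded prime ideal $P$.
\end{enumerate}
If $p=c$ and $n=c+2$, they are also equivalent to
\begin{enumerate}
\item[(c)] a positive multiple of $D$ is the Betti diagram of $\Gamma_*(\cB)$,
where $\cB$ is a line bundle on a smooth connected curve $C\subset\PP^{c+1}$
embedded by a complete linear system.
\end{enumerate}
\end{Theorem}

The proof rests on two lemmas. The first one says that an interlacing
decomposition can be perturbed in all directions. Let $V(D)$ be the space of
diagrams $G$ with $\supp G\subset\supp D$ that satisfy the equations
\begin{equation}\label{hk}
\sum_{i,j}(-1)^ij^\nu G_{ij}=0
\end{equation}
for $0\leq\nu<c$.

\begin{Lemma}\label{perturb}
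Let $D$ be interlacing, of codimension $c$ and projective dimension $p$. There
is a finite set $\cD$ of degree sequences of lengths between $c$ and $p$,
connected under the relation of interlacing, such that the $\pi(d)$ with
$d\in\cD$ span $V(D)$ and $D$ is a linear combination of all of them with
positive coefficients.

Consequently, if $v_d\in V(D)$ is sufficiently close to $\pi(d)$ for each
$d\in\cD$, and $u_1,\ldots,u_r\in V(D)$ are arbitrary, then $D$ is a linear
combination of all the $v_d$ and $u_l$ with positive rational coefficients.
\end{Lemma}

\begin{proof}
Let $d=d^k$ and $d'=d^{k+1}$, and let $q$ be the length of $d$. For each $i\leq
q$ with $d'_i\neq d_i$, let $d^{(i)}$ arise from $d$ by replacing $d_i$ with
$d'_i$. We allow $d'_i=\infty$, which can only happen for $i=q$. Then $d^{(i)}$
is a degree sequence, and $d$ and $d^{(i)}$ interlace. Let $\cD$ consist of
$d^1,\ldots,d^s$ and of these sequences, for all $k$. This set is connected,
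and $\pi(d)\in V(D)$ for $d\in\cD$ by (\ref{lagrange}).

If $d'_i<\infty$, choose $b_i>0$ so that $b_i\pi(d^{(i)})$ and $\pi(d')$ agree
in position $(i,d'_i)$. If $d'_i=\infty$, put $b_i=1$. The diagram
$\pi(d')-\sum_ib_i\pi(d^{(i)})$ is supported on $\supp\pi(d)$, and by
(\ref{lagrange}) it satisfies (\ref{hk}) for $\nu<q$. By Vandermonde's
determinant it equals $\lambda\pi(d)$ for some $\lambda$. Adding small positive
multiples of the relations $\sum_ib_i\pi(d^{(i)})+\lambda\pi(d)-\pi(d')=0$ to
(\ref{chain}), we make all coefficients positive.

Let $V_k$ be the space of diagrams supported on $\bigcup_{l\leq
k}\supp\pi(d^l)$ that satisfy (\ref{hk}) for all $\nu$ less than the length of
$d^k$. Then $V_1$ is spanned by $\pi(d^1)$, and $V_s=V(D)$. Given an element of
$V_{k+1}$, we clear its entries in the new positions $(i,d'_i)$ by subtracting
multiples of the $\pi(d^{(i)})$. If $d'_q=\infty$, we then subtract a multiple
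of $\pi(d^{(q)})$ so that (\ref{hk}) holds for $\nu=q-1$ as well. The result
lies in $V_k$. By induction, the $\pi(d)$ with $d\in\cD$ span $V(D)$.

Spanning $V(D)$ and representing $D$ with positive coefficients is an open
condition on a family of vectors, and it persists when $D$ is replaced by
$D-\eta\sum_lu_l$ with $\eta>0$ small. This gives the last assertion.
\end{proof}

The second lemma is a Bertini theorem for tridiagonal matrices. It holds in
every characteristic.

\begin{Lemma}\label{bertini}
Let $W$ be a smooth irreducible projective variety of dimension at least two.
Let $\cA_1,\ldots,\cA_r,\cB_1,\ldots,\cB_r$ be line bundles on $W$ such that
$\cB_v\otimes\cA_u^{-1}$ is very ample for $u=v$ and globally generated for
$|u-v|=1$. Let $\Phi$ be the vector space of tridiagonal maps
$\phi\colon\bigoplus\cA_u\to\bigoplus\cB_u$.
\begin{enumerate}
\item[(a)] For general $\phi\in\Phi$ the divisor $\Delta$ of $\det\phi$ is
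integral. Outside a closed subset of codimension at least three in $W$, it is
smooth and $\Coker\phi$ is a line bundle on it.
\item[(b)] For each subscheme $\xi\subset W$ of length two, the set of $\phi$
with $\det\phi|_\xi=0$ has codimension at least two in $\Phi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Consider a tridiagonal matrix over $K$ with diagonal entries $\alpha_u$,
and let $\gamma_u$ be the product of its entries in positions $(u,u+1)$ and
$(u+1,u)$. Let $\Sigma$ be the set of matrices at which $\det$ and all
$\partial\det/\partial\alpha_u$ vanish. We claim that $\Sigma$ has codimension
at least three.

The leading principal minors satisfy $f_0=1$ and
$f_u=\alpha_uf_{u-1}-\gamma_{u-1}f_{u-2}$. So if no $\gamma_u$ is zero, then
$f_r$ and $f_{r-1}=\partial f_r/\partial\alpha_r$ do not both vanish, and the
matrix is not in $\Sigma$. If exactly one $\gamma_u$ is zero, the determinant
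is the product of the determinants of two blocks of the previous kind. On
$\Sigma$ both factors must vanish, and this makes three independent conditions.
If at least two $\gamma_u$ are zero, then $\det=0$ is a third condition. This
proves the claim.

Evaluation at a point of $W$ maps $\Phi$ onto the space of tridiagonal
matrices. Hence for general $\phi$ the set $\phi^{-1}(\Sigma)$ has codimension
at least three. At any other point $y\in\Delta$ the matrix has corank one, so
that $\Coker\phi\cong\OO_\Delta$ near $y$.

Now fix $y$ and a value $\phi(y)\notin\Sigma$ of determinant zero. Some
$\partial\det/\partial\alpha_u$ is nonzero there, and by very ampleness the
differential of the $u$th diagonal entry at $y$ can be chosen freely. Thus the
$\phi$ with $\phi(y)\notin\Sigma$ for which $\Delta$ is singular at $y$ form a
set of codimension $\dim W+1$. So for general $\phi$, the divisor $\Delta$ is
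smooth outside $\phi^{-1}(\Sigma)$. It is normal by Serre's criterion, and
connected because it is ample. Hence it is integral.

(b) The set in question is a closed cone, so it is enough to check that its
intersection with the space of diagonal maps has codimension two in that space.
A product of sections vanishes on $\xi$ only if one factor vanishes on $\xi$,
or two factors each vanish at a point of $\xi$. By very ampleness, each of
these is a linear condition of codimension two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sufficient}]
Clearly (c) implies (b), and (b) implies (a) by Theorem \ref{necessary}. Assume
(a). Eisenbud and Schreyer \cite{ES} obtain a pure resolution as the direct
image of a Koszul complex twisted by a line bundle. We use many line bundles at
once, and tie them together by replacing one equation of the Koszul complex
with a tridiagonal matrix.

\medskip
(i) After a shift, all degrees occurring in $D$ lie in an interval $[0,w]$ with
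$w>c$. Put $\mu=w-c$ and $Z=(\PP^1)^\mu$. Let $\cD$ be as in Lemma
\ref{perturb}, and let $\Lambda\geq w+p$ be an integer. For $d\in\cD$ of length
$q$ and $\rho\in\{w+1,\ldots,\Lambda\}^{q-c}$, let $z(d,\rho)\in\ZZ^\mu$
consist of the $w-q$ integers in $[0,w]$ that do not occur in $d$, in
increasing order, followed by $\rho$. For $z=z(d,\rho)$ define
\[
\zeta(z)=\sum_{j=0}^w\binom wj\prod_{l=1}^\mu|z_l-j|\ \epsilon_{j-q_z(j),\,j}.
\]
Only the terms with $j=d_i$ are nonzero, and $d_i-q_z(d_i)=i$. The product of
the distances from $j$ to the other integers in $[0,w]$ is $j!(w-j)!$. Hence
\[
\zeta(z)=w!\sum_{i=0}^q\pi(d)_{i,d_i}\prod_{l=1}^{q-c}(\rho_l-d_i)\
\epsilon_{i,d_i}.
\]
By (\ref{lagrange}) this diagram lies in $V(D)$. For
$\rho=(\Lambda,\ldots,\Lambda)$ the diagram $\zeta(z)/(w!\Lambda^{q-c})$ tends
to $\pi(d)$ as $\Lambda\to\infty$. By Lemma \ref{perturb} we may therefore fix
$\Lambda$ so that $D$ is a linear combination of {\em all} the
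$\zeta(z(d,\rho))$ with positive rational coefficients.

\medskip
(ii) Call $z,z'\in\ZZ^\mu$ {\em adjacent} if $|z_l-z'_l|\leq1$ for all $l$. We
claim that the vectors $z(d,\rho)$ form a connected graph. This is clear for
fixed $d$. Among the vectors belonging to $d$ is the list $z(d)$ of the first
$\mu$ nonnegative integers not occurring in $d$, and
\[
z(d)_l=l-1+|\{i : d_i-i<l\}|.
\]
If $d\leq d'$ interlace, then $d_i-i\leq d'_i-i\leq d_{i+1}-(i+1)$ for all $i$.
So $z(d)$ and $z(d')$ are adjacent, and the claim follows because $\cD$ is
connected.

Choose a walk through all vertices of this graph. Multiply the coefficients
found in (i) by an integer $N$ so that each becomes an integer, at least as
large as the number of visits to its vertex. By pausing at the vertices we
obtain a sequence $z^1,\ldots,z^r$ with adjacent consecutive members and
\[
\sum_{u=1}^r\zeta(z^u)=ND.
\]

\medskip
(iii) Let $W=\PP^{n-1}\times Z$ and $\cH=\OO(1)\boxtimes\cL$, and let
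$f\colon W\to\PP^{n-1}$ be the projection. By adjacency, Lemma \ref{bertini}
applies to $\cB_u=\OO\boxtimes\cN_{z^u}$ and $\cA_u=\cB_u\otimes\cH^{-1}$.
Choose a general tridiagonal map $\phi$ and general sections
$\sigma_1,\ldots,\sigma_{w-1}$ of the very ample bundle $\cH$. Let $Y\subset W$
be defined by $\det\phi$ and the $\sigma_l$, and let $\cF=\Coker\phi|_Y$. By
Lemma \ref{bertini}(a) and the usual Bertini theorems, $Y$ is integral of
dimension $n-1-c\geq1$. Outside a subset of codimension two in $Y$, it is
smooth and $\cF$ is a line bundle. Moreover $\cF$ is Cohen--Macaulay, hence
torsion free on $Y$. It is resolved by the tensor product $\cG$ of the two-term
complex $\phi$ with the Koszul complex of the $\sigma_l$, and
\[
\cG_j=\bigoplus_{u=1}^r\bigl(\OO(-j)\boxtimes(\cN_{z^u}\otimes\cL^{-j})
\bigr)^{\binom wj}.
\]

The subschemes of length two in the fibres of $f$ form a family of dimension
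$n-1+2\mu$. Each of them imposes two conditions on every $\sigma_l$, and by
Lemma \ref{bertini}(b) at least two on $\phi$. So those contained in $Y$ form a
family of dimension at most
\begin{equation}\label{double}
n-1+2\mu-2w=n-1-2c<\dim Y.
\end{equation}
Hence $f$ maps $Y$ birationally onto its image $\Proj S/P$, and $f_*\cF$ is a
torsion free sheaf of rank one on this variety.

\medskip
(iv) The differentials of $\cG$ are linear in $x_1,\ldots,x_n$. So they define
a complex on $\Spec S\times Z$ to which Lemma \ref{push} applies. We obtain a
minimal complex $F$ of graded free $S$-modules with diagram
$\sum_u\zeta(z^u)=ND$, whose sheafification represents $\mathbf{R}f_*\cF$. In
particular, $F$ lives in homological degrees $0,\ldots,p$, and its homology in
positive degrees has finite length. By the acyclicity lemma \cite{PS}, a free
complex of length at most $n$ with this property is a resolution. Thus
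$M=H_0(F)$ has Betti diagram $ND$, and its sheaf is $f_*\cF$. Since $p<n$, the
module $M$ has positive depth and embeds in $\Gamma_*(f_*\cF)$. Therefore $M$
is a rank one module over $S/P$. This proves (b).

\medskip
(v) Let $p=c$ and $n=c+2$, and suppose first that $c\geq2$. Then $Y$ is a
smooth curve and $\cF$ is a line bundle. The number $n-1-2c$ in (\ref{double})
is negative, so $f$ embeds $Y$. As $M$ has depth two, $M=\Gamma_*(f_*\cF)$.

The $i$th term of the Koszul resolution of $\OO_Y$ is, for $1\leq i\leq w$, a
sum of bundles $\cH^{-j}$ with $j\geq1$. The bundle $\cH^{-j}\otimes
f^*\OO(1)$ has no cohomology if $j=1$, and has cohomology only in degree $\dim
W=w+1$ if $j\geq2$. Hence $H^0(Y,f^*\OO(1))=S_1$, and the embedding is given by
a complete linear system.

If $c=1$, a multiple of $D$ equals
$\sum_{u=1}^r(\epsilon_{0,\alpha_u}+\epsilon_{1,\gamma_u})$, where $r\geq 2$
and the pairs $(\alpha_u,\gamma_u)$ run through $d^1,\ldots,d^s$ in order, with
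repetitions. Interlacing means that $\gamma_u>\alpha_v$ for $|u-v|\leq1$. By
Lemma \ref{bertini}, the cokernel of a general tridiagonal map
$\bigoplus\OO_{\PP^2}(-\gamma_u)\to\bigoplus\OO_{\PP^2}(-\alpha_u)$ is a line
bundle on a smooth plane curve of degree at least two. It has the required
resolution, and (c) follows.
\end{proof}

For example, no positive combination of $\pi(0,2,3,4,6,8)$ and
$\pi(0,2,4,5,6,8)$ belongs to a rank one module. As soon as one adds a positive
multiple of $\pi(0,2,3,5,6,8)$, however small, a multiple of the sum belongs to
a line bundle on a smooth curve in $\PP^6$.

We also obtain a converse to the multiplicity conjecture.

\begin{Corollary}\label{multiplicity}
Let $(0,m_1,\ldots,m_c)<(0,M_1,\ldots,M_c)$ be degree sequences. Consider all
pairs $(C,\cB)$ as in Theorem {\em\ref{sufficient}(c)} for which these are the
minimal and the maximal shifts of $\Gamma_*(\cB)$. Then the values of $\deg
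C/h^0(\cB)$ are exactly the rational numbers $x$ with
\[
\frac{1}{c!}\prod_{i=1}^cm_i<x<\frac{1}{c!}\prod_{i=1}^cM_i.
\]
\end{Corollary}

\begin{proof}
A diagram (\ref{chain}) has these extreme shifts if and only if its chain
starts at the first sequence and ends at the second. Then $e(D)/D_{00}$ is a
mean, with positive weights, of the strictly increasing numbers $d^k_1\cdots
d^k_c/c!$. This gives the inequalities. Conversely, join the two sequences by a
chain in which each step raises one entry by one. Consecutive members of this
chain interlace, and the weights can be chosen to give any prescribed $x$. Now
apply Theorem \ref{sufficient}.
\end{proof}

\section{Prime ideals}

We turn to Question 2. For a diagram $D$, let $D[t]$ be the diagram with
entries $D[t]_{ij}=D_{i,j-t}$, and let $m_0(D)$ be the least $j$ with
$D_{0j}\neq0$.

\begin{Theorem}\label{prime}
Let $n\geq4$.
\begin{enumerate}
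\item[(a)] Let $I\neq\mm$ be a graded prime ideal which is not principal. Then
$D=\bar\beta(I)$ is interlacing, of codimension one and of projective dimension
at most $n-2$, and $e(D)\leq m_0(D)$.
\item[(b)] Let $\chara K=0$, and let $D$ be an interlacing diagram with integer
entries, of codimension one and of projective dimension at most $n-2$. Then
there is an $N_0$ such that for all integers $N\geq N_0$ and $t\geq
Ne(D)-m_0(D)$ there is a graded prime ideal $I$ of height two with
$\bar\beta(I)=ND[t]$. The variety $\Proj S/I$ can be chosen normal, and smooth
if $n\leq6$.
\end{enumerate}
\end{Theorem}

By (a), the range of $t$ in (b) is the largest possible one. We shall construct
$I$ as a general quotient of a vector bundle, in the manner of Bruns \cite{Br}
and of Chang's filtered Bertini theorem \cite{C1}. The bundle is assembled from
the following pieces, which we call {\em blocks}.

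A block {\em of the first kind} is a pair $(E,A)$, where $E$ is a graded module
with locally free sheaf and with a pure resolution of some type $d$ of length
at most $n-2$, and $A=S(-d_0)^{\rank E}$. Its diagram is $\beta(E)-(\rank
E)\epsilon_{0,d_0}$. A block {\em of the second kind} is a pair
$(E,A)=(S(-a),S(-b))$ with $a<b$. We denote it by $\langle a,b\rangle$, and its
diagram is $\epsilon_{0,a}+\epsilon_{1,b}$.

\begin{Lemma}\label{blocks}
Let $D$ be as in Theorem {\em\ref{prime}(b)}, with chain $d^1<\cdots<d^s$.
There is a finite set of blocks, containing all $\langle d^k_0,d^k_1\rangle$,
such that for all $N\gg0$ the diagram $ND$ is a sum of their diagrams in which
each block occurs at least $n$ times. Each $E$ is generated in one of the
degrees $d^1_0,\ldots,d^s_0$.
\end{Lemma}

\begin{proof}
Let $\cD$ be as in Lemma \ref{perturb}, and let $d\in\cD$ have length $q$. For
$\Lambda\gg0$ there is, by \cite{ES}, a module of finite length with a pure
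resolution of type
\[
(-\Lambda-(n-q-1),\ldots,-\Lambda-1,-\Lambda,d_0,\ldots,d_q).
\]
Its $(n-q)$th syzygy module $E$ defines a block of the first kind, and
$\beta_{i,d_i}(E)$ is proportional to
$\pi(d)_{i,d_i}/\prod_{l=0}^{n-q-1}(d_i+\Lambda+l)$. So the ray of $\beta(E)$
tends to that of $\pi(d)$ as $\Lambda\to\infty$. The alternating sum of the
entries of $\pi(d)$ is zero, so the same holds for the diagram of the block,
which lies in $V(D)$. We fix a large $\Lambda$ and take these blocks, for all
$d\in\cD$.

We add blocks whose diagrams generate the group of integral points of $V(D)$.
Let $d=d^k$, and let $i\geq2$ with $d_i<\infty$. On $\PP^{n-1}$ put
$\cG_i=\OO(d_i)$, and for $\nu=i-1,\ldots,0$ let $\cG_\nu$ be the kernel of the
evaluation map
\[
H^0(\cG_{\nu+1}(-d_\nu))\otimes\OO(d_\nu)\longrightarrow\cG_{\nu+1}.
\]
If $\cG_{\nu+1}$ is $(-d_\nu)$-regular, this map is onto and the cohomology
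sequence shows that $\cG_\nu$ is $(1-d_\nu)$-regular. As $1-d_\nu\leq
-d_{\nu-1}$, descending induction shows that all these maps are onto. Dualizing
gives an exact sequence of vector bundles
\[
0\to\OO(-d_i)\to\OO(-d_{i-1})^{b_{i-1}}\to\cdots\to\OO(-d_0)^{b_0}\to
\cG_0^*\to0.
\]
By the acyclicity lemma, the corresponding complex of free modules is a
resolution. We obtain a block of the first kind whose diagram lies in $V(D)$,
has the entry $1$ in position $(i,d_i)$, and is otherwise supported in the
columns $0,\ldots,i-1$.

With these blocks we can reduce any integral point of $V(D)$ to one supported
in the columns $0$ and $1$, and the two column sums are then equal. Such a
diagram is an integral combination of the diagrams of the blocks $\langle
d^k_0,d^k_1\rangle$ and $\langle d^{k+1}_0,d^k_1\rangle$. Indeed, these blocks
exist by interlacing, and they are the edges of a connected bipartite graph on
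the positions of $\supp D$ in these two columns.

Let $v_1,\ldots,v_r$ be the diagrams of all blocks chosen. By Lemma
\ref{perturb} there are positive integers $N_1$ and $\alpha_l$ with
$N_1D=\sum\alpha_lv_l$. We also have $D=\sum\gamma_lv_l$ with integers
$\gamma_l$. If $N=xN_1+y$ with $0\leq y<N_1$, then
$ND=\sum(x\alpha_l+y\gamma_l)v_l$, and for $N\gg0$ all coefficients are at
least $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
(a) Let $f\in I$ be a nonzero form of least degree. It is irreducible, so
$I/(f)$ is a rank one module over the domain $S/(f)$, of multiplicity $\deg f$.
As $f$ is a minimal generator of $I$, we have $\beta(I/(f))=\bar\beta(I)$. This
diagram is interlacing by Theorem \ref{necessary}, and $e(D)=\deg f\leq
m_0(D)$. The bound on the projective dimension holds because $S/I$ has positive
depth.

\medskip
(b) Write $ND$ as in Lemma \ref{blocks}, and put $t_0=Ne(D)-t$, so that
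$t_0\leq d^1_0$. Let $B$ be the direct sum of $S(-t_0)$ and of the first
members of the blocks, and let $A$ be the direct sum of their second members,
all taken with their multiplicities. Then $A$ is free, $\rank B=\rank A+1$, the
sheaf $\tilde B$ is locally free, and $B=\Gamma_*(\tilde B)$ since $B$ has
depth at least two. Let $B^{\leq u}$ be the sum of those summands of $B$ that
are generated in degree at most $u$.

To each basis element of $A$ we assign a {\em level}. This is its degree if it
comes from a block of the first kind, and its degree minus one otherwise.
Define a map $\psi\colon A\to B$ of degree zero by sending each basis element
of level $u$ to a general element of $B^{\leq u}$ of the same degree.

\medskip
(i) For $u\geq d^1_0$, the rank of $B^{\leq u}$ exceeds the number of basis
elements of level at most $u$ by
\[
1+(\text{the number of blocks }\langle a,b\rangle\text{ with }a\leq u<b-1).
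\]
If also $u<d^s_0$, choose $k$ with $d^k_0\leq u<d^{k+1}_0$. By interlacing,
$u<d^k_1-1$. So the block $\langle d^k_0,d^k_1\rangle$ is counted, and the
excess is greater than $n$.

Write $A=A'\oplus A''$, where $A'$ is spanned by the basis elements of level
less than $d_0^s$. We choose their images in the order of increasing level. At
each step we take a general element of a generating space of sections of a
vector bundle of rank greater than $n$, namely of a twist of the quotient of
$\tilde B^{\leq u}$ by the sections already chosen. Such a section vanishes
nowhere on $\PP^{n-1}$. Hence $\tilde A'$ is a subbundle of $\tilde B$.

\medskip
(ii) The basis elements of $A''$ are sent to general elements of $B$, in
degrees at least $d_0^s$, and $B/A'=\Gamma_*(\tilde B/\tilde A')$. Thus $\tilde
A''\to\tilde B/\tilde A'$ is a general map between vector bundles whose ranks
differ by one, and the bundle of homomorphisms between them is globally
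generated. In characteristic zero such a map drops rank on a subscheme $X$
which is empty, or locally Cohen--Macaulay of codimension two with singular
locus of codimension at least six in $\PP^{n-1}$, and its cokernel is a twist
of $\cI_X$; see \cite[Section 4.1]{Ba}. In particular $\psi$ is injective.
Since $H^1_*(\tilde A)=0$, the module $J=\Coker\psi$ is a shift of the
saturated ideal $I=\Gamma_*(\cI_X)$.

\medskip
(iii) The basis elements from blocks of the second kind are mapped into $\mm
B$. The others have linearly independent images in $B/\mm B$, because they are
general and each $E$ has at least $\rank E$ minimal generators. The long exact
sequence of $\Tor$ now gives
\[
\beta(J)=\epsilon_{0,t_0}+ND.
\]
So $J$ is not free, and $X\neq\emptyset$. By (\ref{lagrange}), the first Chern
class of $\tilde J$ is $-t_0+Ne(D)=t$. Hence $J\cong I(t)$. As $t_0\leq
m_0(D)$, we conclude that $\bar\beta(I)=ND[t]$.

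\medskip
(iv) By (ii), the scheme $X$ is normal, and it is smooth if $n\leq6$. It
remains to see that $X$ is connected. Since $n\geq4$ we have $H^2_*(\tilde
A)=0$, so that $H^1(\cI_X)$ is a quotient of $H^1(\tilde B(-t))$. The summands
of $\tilde B$ are a line bundle and vector bundles from a finite list which
does not depend on $N$. Therefore $H^1(\tilde B(-t))=0$ as soon as $t$ exceeds
a bound independent of $N$. Because $t\geq Ne(D)-m_0(D)$, this is the case for
$N\gg0$. Then $X$ is connected and normal, and $I$ is prime.
\end{proof}

\begin{Remarks}
{\em (a) Let $I$ be perfect of height two, with generators of degrees
$\alpha_0\leq\cdots\leq\alpha_r$ and relations of degrees
$\gamma_1\leq\cdots\leq\gamma_r$. The chain of $\bar\beta(I)$ consists of the
pairs $(\alpha_u,\gamma_u)$ with $u\geq 1$, and it interlaces if and only if
$\gamma_u>\alpha_{u+1}$ for $1\leq u<r$. This is the classical criterion for
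smooth arithmetically Cohen--Macaulay space curves, see \cite{Sa} and
\cite{GM}.

(b) In general one cannot take $N_0=1$ in Theorem \ref{prime}. The diagram
$D=2\pi(0,1,2)+\pi(0,1)$ is integral and interlacing, and $e(D)=1$. But a prime
ideal of height two that contains a linear form is a complete intersection.

(c) In the second half of Theorem \ref{prime} the height is always two. The
theorem does not say which diagrams occur for prime ideals of a prescribed
height at least three. In particular it does not decide which degree sequences
belong to Cohen--Macaulay domains $S/I$ with a pure resolution.}
\end{Remarks}

\end{document}
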